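\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{structure}{Structure of the article}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Fatou components of post-critically finite maps]{Fatou components and eigenvalues of post-critically finite endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Fatou set of a post-critically finite endomorphism of $\PP^k$ consists of the basins of finitely many superattracting cycles, in every dimension and with no assumption on the post-critical hypersurface. In particular, such maps have no wandering domains. We also show that post-critical finiteness is inherited by periodic subvarieties, and that every non-zero eigenvalue of a cycle has modulus greater than one, as conjectured by Le.
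\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon\PP^k\to\PP^k$ be a holomorphic endomorphism of complex projective space, of degree $d\geq2$. The points near which the iterates $f^n$ form a normal family make up the \emph{Fatou set} of $f$, and a connected component of this set which is not eventually periodic is a \emph{wandering domain}. Sullivan \cite{Sul85} proved that there are no wandering domains when $k=1$. For $k\geq2$ they do occur, as shown by Astorg, Buff, Dujardin, Peters and Raissy \cite{ABDPR16}. It is therefore natural to ask for which maps the one-dimensional picture survives.

The first class to consider is that of the maps with the simplest critical orbits. Write $C(f)$ for the critical hypersurface of $f$. We call $f$ \emph{post-critically finite} if the \emph{post-critical set}
\[
P:=\bigcup_{n\geq1}f^n(C(f))
\]
is algebraic. In several variables these maps were first studied by Forn\ae ss and Sibony \cite{FS92,FS94}, and Koch \cite{Koc13} obtained many examples, in all dimensions, from Teichm\"uller theory. The \emph{eigenvalues} of a periodic point $p$ of period $m$ are those of $Df^m(p)$. The cycle of $p$ is \emph{superattracting} if they all vanish, and \emph{repelling} if they all have modulus greater than one.

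For $k=1$ it is classical that every Fatou component of a post-critically finite map lies in a superattracting basin. This suggests the following.

\begin{question}\label{q:fatou}
Does every Fatou component of a post-critically finite endomorphism of $\PP^k$ lie in the basin of a superattracting cycle? In particular, is such a map free of wandering domains?
\end{question}

For $k=2$ the answer is affirmative. This is due to Forn\ae ss and Sibony under a hyperbolicity assumption on $\PP^2\setminus P$, and to Rong \cite{Ron08} in general, building on work of Ueda \cite{Ued98}. For $k\geq 3$, the results known to us require further hypotheses. Rong showed that the Fatou set is empty for the subclass of $k$-critically finite maps. Astorg \cite{Ast20} gave an affirmative answer assuming both a transversality condition on $P$ and Kobayashi hyperbolicity of its complement. Our main result answers Question~\ref{q:fatou} in general.

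\begin{thm}[Only superattracting basins]\label{thm:main}
Let $f\colon\PP^k\to\PP^k$ be a post-critically finite endomorphism of degree at least two, where $k\geq1$. Then $f$ has finitely many superattracting cycles, and its Fatou set is the union of their basins. In particular, $f$ has no wandering domains.
\end{thm}

The plan of the proof has a parallel in the study of wandering domains of entire functions by Fagella, Ferreira and Pardo-Sim\'on \cite{FFP25}, which develops an idea from \cite{Sul85}. They delete the singular orbits, so that the orbit of a domain becomes a tower of coverings, and they mark this tower with the orbit of a point. Either the marked surfaces have a geometric limit, which cannot be of finite type, or the marked points sink into collars.

We delete $P$, mark its complement with an orbit in the Fatou set, and also pass to a limit. Collars are replaced by punctured polydiscs along a resolution of $P$. The new feature is that an orbit can sink into a collar in some directions only. We show that, in the limit, the inverse branches of the tower forget these directions and become a single map on the universal cover of a quasi-projective manifold. Such a manifold is the analogue of a surface of finite type, and normality forces it to project to a point of $\PP^k$. Neither hyperbolic metrics nor deformations are needed.

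This argument shows that orbits in the Fatou set converge to cycles. To identify these cycles we must control $f$ on invariant subvarieties, which may lie in the singular locus of $P$. Whether such restrictions are again post-critically finite is the problem of post-critical finiteness ``all the way down''. It was treated by Jonsson \cite{Jon98} for $k=2$, and by Astorg \cite{Ast20} under a regularity condition on $P$. No condition is necessary.

\begin{thm}[Post-critical finiteness passes to subvarieties]\label{thm:down}
Let $f$ be as in Theorem~\ref{thm:main}, and let $V\subset\PP^k$ be an irreducible subvariety. There is an algebraic subset $A\subsetneq V$ such that, for every $n\geq1$ and every irreducible subvariety $V'$ with $f^n(V')=V$,
\[
f^n\colon V'\setminus f^{-n}(A)\to V\setminus A
\]
is an unramified holomorphic covering between complex manifolds. In particular, if $f^m(V)=V$, then the branch loci of all iterates of $f^m|_V$ lie in one proper algebraic subset of $V$.
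\end{thm}

In dimension one, every cycle of a post-critically finite map is superattracting or repelling. Le \cite{Le22} conjectured an affirmative answer to the corresponding question in $\PP^k$.

\begin{question}[Le]\label{q:eig}
Is every eigenvalue of a periodic point of a post-critically finite endomorphism of $\PP^k$ either zero or of modulus greater than one?
\end{question}

Le proved this for $k=2$ and, in any dimension, for cycles outside $P$ \cite{Le22}. He also proved it for Astorg's class of maps that are weakly post-critically finite all the way down \cite{Le}. With the help of Theorem~\ref{thm:down} we obtain the full conjecture.

\begin{thm}[Eigenvalues and unstable manifolds]\label{thm:eig}
Let $f$ be as in Theorem~\ref{thm:main}, and let $p$ be a periodic point with exactly $e$ non-zero eigenvalues, counted with multiplicity. Then
\begin{enumerate}[label={\normalfont(\alph*)}]
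\item each of these eigenvalues has modulus greater than one;
\item the local unstable manifold of $p$ is contained in a periodic algebraic variety of dimension~$e$.
\end{enumerate}
\end{thm}

For a general endomorphism, a repelling cycle may lie outside the support of the measure of maximal entropy. Ji \cite{Ji23} excluded this for post-critically finite maps of $\PP^2$. The same holds in every dimension.

\begin{cor}\label{cor:rep}
Let $f$ be as in Theorem~\ref{thm:main}. Every cycle of $f$ that avoids $C(f)$ is repelling and lies in the support of the measure of maximal entropy.
\end{cor}

\begin{structure}
Section~\ref{sec:prelim} collects background on Fatou maps and on singularities, and establishes a maximum principle. In Section~\ref{sec:main} we prove Theorem~\ref{thm:main}, using Theorem~\ref{thm:eig} in the last step. Theorem~\ref{thm:down} is proved in Section~\ref{sec:down}, and Theorem~\ref{thm:eig} and Corollary~\ref{cor:rep} in Section~\ref{sec:eig}. These last two sections do not depend on Section~\ref{sec:main}.
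\end{structure}

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
We write $\D$ for the unit disc and $\D^*:=\D\setminus\{0\}$. Convergence of maps is always locally uniform. From now on $f$ is as in Theorem~\ref{thm:main}, and $X:=\PP^k\setminus P$. The map $f$ is finite and open, and
\begin{equation}\label{eq:tower}
f^n\colon f^{-n}(X)\to X\quad\text{is a holomorphic covering for every } n\geq1.
\end{equation}
This is the only way in which post-critical finiteness is used. It remains true if $f$ is replaced by an iterate.

\subsection{Fatou maps}
Let $F\colon\C^{k+1}\to\C^{k+1}$ be a homogeneous polynomial lift of $f$, and let $G:=\lim d^{-n}\log\|F^n\|$ be its Green function; see \cite{Sib99}. The function $G$ is continuous on $\C^{k+1}\setminus\{0\}$, and satisfies
\[
G(\lambda Z)=G(Z)+\log|\lambda|,\qquad G\circ F=d\cdot G.
\]
Hence the sets $\{|G|\leq C\}$ are compact subsets of $\C^{k+1}\setminus\{0\}$, and $\Sigma:=\{G=0\}$ is $F$-invariant.

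\begin{defi}[Fatou map]
A holomorphic map from a complex manifold to $\PP^k$ is a \emph{Fatou map} if, near each point, it lifts to a holomorphic map into $\C^{k+1}$ with values in $\Sigma$.
\end{defi}

This notion and the next lemma are essentially Ueda's \cite{Ued98}. We include the short proof.

\begin{lemma}\label{lem:ueda}
Let $N$ be a complex manifold.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item The Fatou maps $N\to\PP^k$ form a compact family, invariant under post-composition with $f$. Every Fatou map defined on $\C^r$ is constant.
\item Let $\theta_i,g_i\colon N\to\PP^k$ be holomorphic maps with $f^{n_i}\circ g_i=\theta_i$, and suppose that $(\theta_i)$ converges. Then $(g_i)$ is normal. If $n_i\to\infty$, all its limits are Fatou maps.
\end{enumerate}
\end{lemma}

\begin{proof}
Two local lifts with values in $\Sigma$ differ by a holomorphic factor of modulus one, which is locally constant. So a Fatou map has such a lift on every simply connected domain. Part (a) now follows from the theorems of Montel and Liouville.

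Part (b) is local. On a small ball, and for large $i$, choose lifts $\hat\theta_i$ of $\theta_i$ with $|G\circ\hat\theta_i|\leq C$, and any holomorphic lifts $\hat g_i$ of $g_i$. Then $F^{n_i}\circ\hat g_i$ equals $\hat\theta_i$ times a non-vanishing holomorphic function. Dividing $\hat g_i$ by a $d^{n_i}$-th root of this function, we arrange that $F^{n_i}\circ\hat g_i=\hat\theta_i$. Thus $|G\circ\hat g_i|\leq Cd^{-n_i}$, and Montel's theorem gives both claims.
\end{proof}

Being local, part (b) also applies to maps whose domains exhaust $N$. The following maximum principle will be used in the proofs of both Theorem~\ref{thm:main} and Theorem~\ref{thm:eig}.

\begin{lemma}[Maximum principle]\label{lem:max}
Let $A\subset\PP^k$ be algebraic, and let $K$ be a relatively closed subset of $\PP^k\setminus A$. Suppose that for each $y\in K$ there is a non-constant Fatou map $\phi\colon\D\to\PP^k$ with $\phi(0)=y$ and $\phi(\D)\subset K$. Then $K$ is empty.
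\end{lemma}

\begin{proof}
Otherwise there is a homogeneous polynomial $h$, of degree $m$ say, which vanishes on $A$ but not on all of $K$. The function
\[
u([Z]):=|h(Z)|\,\|Z\|\,e^{-(m+1)G(Z)}
\]
is well defined and continuous on $\PP^k$, and vanishes on $A$. Since $\overline K\subset K\cup A$, its restriction to $K$ attains a positive maximum at some $y\in K$. Take $\phi$ as in the statement, and a lift $\hat\phi\colon\D\to\Sigma$. The Euclidean norm of the holomorphic map $h(\hat\phi)\,\hat\phi\colon\D\to\C^{k+1}$ is $u\circ\phi$, which is maximal at $0$. Hence this map is a non-zero constant, and so $\phi$ is constant, a contradiction.
\end{proof}

\begin{cor}[Manifolds of finite type]\label{cor:finite}
Let $S$ be a connected quasi-projective manifold. If an algebraic morphism $\phi\colon S\to\PP^k$ is a Fatou map, then it is constant.
\end{cor}

\begin{proof}
Let $Y$ be the Zariski closure of $\phi(S)$. By Chevalley's theorem, $\phi(S)$ contains $K:=Y\setminus A$ for some algebraic set $A\subsetneq Y$. If $\phi$ is not constant, then every point of $\phi^{-1}(K)$ is the centre of a small holomorphic disc in $\phi^{-1}(K)$ on which $\phi$ is not constant. This contradicts Lemma~\ref{lem:max}.
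\end{proof}

\subsection{Results on singularities}
We shall use four standard theorems. Below, $cL$ denotes the open cone over a compact space $L$; the cone over the empty set is a point.

\begin{thm}[Resolution, \cite{Hir64}]\label{thm:hironaka}
There are a projective manifold $M$ and a birational morphism $\pi\colon M\to\PP^k$, which is an isomorphism over $X$, such that $E:=\pi^{-1}(P)$ is a divisor with simple normal crossings.
\end{thm}

\begin{thm}[Whitney, Thom, Mather; see {\cite[Part I, Chapter 1]{GM88}}]\label{thm:whitney}
The set $P$ has a finite partition into connected, smooth, locally closed algebraic sets, called \emph{strata}, with the following property. Each point of a stratum $S$ has an open neighbourhood $W\subset\PP^k$ such that $B:=W\cap S$ is a topological ball and there is a homeomorphism of pairs
\[
(W,W\cap P)\simeq(B\times cL,\,B\times cL_0),
\]
where $L_0\subset L$ are compact spaces and $B$ corresponds to $B\times\{\mathrm{vertex}\}$.
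\end{thm}

We count $X$ as a further stratum, so that the strata partition $\PP^k$.

\begin{thm}[Conic structure, \cite{BV72}]\label{thm:conic}
Let $A'$ be an analytic subset of a neighbourhood of $0\in\C^e$. If $B'\subset B$ are sufficiently small balls centred at $0$, then the inclusion $B'\setminus A'\to B\setminus A'$ is a homotopy equivalence.
\end{thm}

\begin{thm}[Approximation, \cite{Art68}]\label{thm:artin}
Let $R(z,w)=0$ be a finite system of convergent power series equations, and let $w=\psi(z)$ be a formal solution with $\psi(0)=0$. For every $\nu$ there is a convergent solution which agrees with $\psi$ in all degrees up to $\nu$.
\end{thm}

In particular, a formal power series which is algebraic over $\C(z_1,\dots,z_e)$ converges, since its minimal polynomial has only finitely many roots.

\section{Limits of marked orbits: Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section we follow an orbit of the Fatou set in the manifold $M$ of Theorem~\ref{thm:hironaka}, and study the inverse branches of the coverings \eqref{eq:tower} along it. We identify $M\setminus E$ with $X$.

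\subsection{Geometric tools: collars and limit branches}
Partition $M$ according to the set of irreducible components of $E$ that pass through a point. The connected components of the parts will be called \emph{faces}. There are finitely many faces, each is a connected quasi-projective manifold, and $X$ is one of them.

Let $S$ be a face of dimension $s\geq1$, and let $r:=k-s$. A \emph{collar} along $S$ is a chart $Q\simeq\D^s\times\D^r$ of $M$, with coordinates $(t,u)$, in which
\[
E\cap Q=\{u_1\cdots u_r=0\},\qquad S\cap Q=\D^s\times\{0\}.
\]
Every point of $S$ lies in a collar. We allow $r=0$, in which case the variable $u$ is absent.

\begin{defi}[Limit branch]
A map $g\colon S\cap Q\simeq\D^s\to\PP^k$ is a \emph{limit branch} in $Q$ if it is the limit of holomorphic maps $g_i\colon\D^s\to\PP^k$ such that
\begin{equation}\label{eq:branch}
f^{n_i}(g_i(t))=\pi(t,u^i),\qquad\text{where } n_i\to\infty,\quad u^i\in(\D^*)^r,\quad u^i\to0.
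\end{equation}
\end{defi}

By Lemma~\ref{lem:ueda}, every sequence satisfying \eqref{eq:branch} has a convergent subsequence, and limit branches are Fatou maps. The slices $\{u=\mathrm{const}\}$ of two overlapping collars do not match. The key point is that this discrepancy disappears in the limit.

\begin{lemma}[Continuation of limit branches]\label{lem:continue}
Let $Q$ and $Q'$ be collars along $S$, and let $b\in S\cap Q\cap Q'$. Every limit branch in $Q$ has the same germ at $b$ as some limit branch in $Q'$. Consequently, every germ of a limit branch extends to a Fatou map on the universal cover of $S$.
\end{lemma}

\begin{proof}
Let $g=\lim g_i$, with $g_i$ as in \eqref{eq:branch}. For $\zeta\in\C^r$ write $u^ie^\zeta:=(u^i_1e^{\zeta_1},\dots,u^i_re^{\zeta_r})$. The convex domains
\[
\Omega_i:=\D^s\times\{\zeta\in\C^r:\operatorname{Re}\zeta_l<-\log|u^i_l|\text{ for all }l\}
\]
exhaust $\D^s\times\C^r$, and the map $(t,\zeta)\mapsto\pi(t,u^ie^\zeta)$ sends $\Omega_i$ into $X$. By \eqref{eq:tower} there is a holomorphic map $\Gamma_i\colon\Omega_i\to\PP^k$ with
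\[
f^{n_i}(\Gamma_i(t,\zeta))=\pi(t,u^ie^\zeta),\qquad\Gamma_i(t,0)=g_i(t).
\]
Since $\pi(t,u^ie^\zeta)\to\pi(t,0)$, Lemma~\ref{lem:ueda}(b) shows that $(\Gamma_i)$ is normal and that its limits are Fatou maps on $\D^s\times\C^r$. By Lemma~\ref{lem:ueda}(a) they do not depend on $\zeta$. Hence
\begin{equation}\label{eq:forget}
\Gamma_i(t,\zeta)\to g(t)\quad\text{on }\D^s\times\C^r.
\end{equation}

Let $(t',v)$ be the coordinates of $Q'$. Near $b$, the functions $u_l$ and $v_l$ are reduced equations of the same components of $E$, after reordering. So the change of coordinates has the form
\[
t=\tau(t',v),\qquad u=v\,e^{\eta(t',v)},
\]
with $\tau$ and $\eta$ holomorphic. Write $b=(t_b,0)$ in $Q$. For large $i$, the point $(t_b,u^i)$ of $Q$ lies in $Q'$; let $(t'_i,v^i)$ be its coordinates there. Then $v^i\in(\D^*)^r$, $v^i\to0$, and $t_i'$ tends to the $t'$-coordinate $t'_b$ of $b$. Let $g_i'\colon\D^s\to\PP^k$ be the lift of $t'\mapsto\pi(t',v^i)$ under $f^{n_i}$ such that $g'_i(t'_i)=g_i(t_b)$. Along a subsequence, $g_i'$ converges to a limit branch $g'$ in $Q'$.

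On a small fixed ball about $t'_b$, and for large $i$, we have
\[
g'_i(t')=\Gamma_i\bigl(\tau(t',v^i),\ \eta(t',v^i)-\eta(t'_i,v^i)\bigr).
\]
Indeed, both sides lift the same map under the covering \eqref{eq:tower}, and they agree at $t_i'$. The second argument of $\Gamma_i$ stays bounded, so \eqref{eq:forget} gives $g'(t')=g(\tau(t',0))$. That is, $g'=g$ near $b$.

Every path in $S$ is covered by finitely many collars. Thus a germ of a limit branch can be continued analytically along every path, through germs of limit branches. The last claim follows from the monodromy theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We first show that an orbit in the Fatou set can only accumulate on faces that are contracted by $\pi$.

\begin{lemma}\label{lem:contracted}
Let $x$ be a point of the Fatou set whose orbit lies in $X$. If this orbit accumulates in $M$ at a point $b$ of a face $S$, then $\pi|_S$ is constant.
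\end{lemma}

\begin{proof}
We may assume that $\dim S\geq1$. Take a collar $Q$ containing $b=(t_b,0)$, and a sequence $n_i\to\infty$ such that $f^{n_i}(x)=(t_i,u^i)\to b$. Let $g_i$ be the solution of \eqref{eq:branch} with $g_i(t_i)=x$. Along a subsequence, $g_i$ converges to a limit branch $g$ with $g(b)=x$. Since $x$ is in the Fatou set, we may also assume that $f^{n_i}$ converges to a holomorphic map $h$ near $x$. Letting $i\to\infty$ in \eqref{eq:branch}, we obtain
\begin{equation}\label{eq:section}
h\circ g=\pi\quad\text{on a neighbourhood of $b$ in $S$.}
\end{equation}

Let $\sigma\colon\widetilde S\to S$ be the universal cover, and fix $\tilde b\in\sigma^{-1}(b)$. By Lemma~\ref{lem:continue}, there is a Fatou map $\tilde g\colon\widetilde S\to\PP^k$ which equals $g\circ\sigma$ near $\tilde b$. By Lemma~\ref{lem:ueda}(a), a subsequence of $(f^{n_i}\circ\tilde g)$ converges on all of $\widetilde S$ to a Fatou map $\phi$. By \eqref{eq:section}, we have $\phi=\pi\circ\sigma$ near $\tilde b$, and hence everywhere. Therefore $\pi|_S$ is a Fatou map, and it is constant by Corollary~\ref{cor:finite}.
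\end{proof}

Let $Y\subset\PP^k$ be the finite set consisting of the images of the faces on which $\pi$ is constant. The set $\bigcup_n f^{-n}(P)$ has zero volume and $M$ is compact. So, by Lemma~\ref{lem:contracted}, the orbit of almost every point of the Fatou set accumulates only on $Y$. An orbit with finitely many accumulation points converges to a cycle. Hence almost every point of the Fatou set converges to one of the finitely many cycles contained in $Y$.

We claim that the set of points converging to a cycle which is not superattracting has zero volume. Let $p$ be a point of such a cycle. By Theorem~\ref{thm:eig}(a), there are an iterate $f^m$ fixing $p$ and coordinates $(z,w)\in\C^e\times\C^{k-e}$ centred at $p$, with $e\geq1$, such that
\[
Df^m(p)(z,w)=(Lz,0)\qquad\text{and}\qquad\|Lz\|\geq3\|z\|.
\]
Take a compact convex neighbourhood $O$ of $p$ on which $\|Df^m-Df^m(p)\|\leq1$, with respect to the norm $\max(\|z\|,\|w\|)$. If two points of $O$ satisfy $\|w-w'\|\leq\|z-z'\|$, then so do their images under $f^m$, and $\|z-z'\|$ is at least doubled. Therefore the compact set of points whose $f^m$-orbit stays in $O$ meets each slice $\{w=\mathrm{const}\}$ at most once, and so has zero volume. Its preimages under the iterates of $f$ also have zero volume, which proves the claim.

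It follows that every Fatou component $U$ meets the basin of a superattracting cycle contained in $Y$. This basin is open, so by normality and the identity theorem it contains $U$. Some iterate then maps $U$ into a component containing a point of the cycle, so $U$ is eventually periodic. Conversely, every superattracting basin lies in the Fatou set, and hence every superattracting cycle lies in $Y$. This proves Theorem~\ref{thm:main}.\qed

\section{Coverings over strata: Proof of Theorem \ref{thm:down}}\label{sec:down}

We now extend the tower \eqref{eq:tower} across $P$. The underlying principle, familiar from Zariski's work on equisingularity, is that a branched covering is determined by its unbranched part. What matters for us is that one stratification, that of Theorem~\ref{thm:whitney}, serves all the iterates at once.

\begin{lemma}[Coverings over strata]\label{lem:strata}
For every stratum $S$ and every $n\geq1$, the map $f^n\colon f^{-n}(S)\to S$ is a covering, and its local sections are holomorphic.
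\end{lemma}

\begin{proof}
By \eqref{eq:tower} we may assume that $S\subset P$. Let $W\simeq B\times cL$ be as in Theorem~\ref{thm:whitney}, and let $W_1,\dots,W_m$ be the components of $f^{-n}(W)$.

For any connected open set $W'\subset\PP^k$, each component of $f^{-n}(W')$ is mapped onto $W'$, because $f^n$ is open and proper. Moreover, deleting a hypersurface does not disconnect a domain. So the number of these components equals the number of components of the covering space $f^{-n}(W'\setminus P)$ of $W'\setminus P$.

Let $y\in B$. Products of small balls about $y$ with truncated cones form a basis of neighbourhoods $W'$ of $y$ for which the inclusion $W'\setminus P\to W\setminus P$ is a homotopy equivalence. For each of them, therefore, $f^{-n}(W')$ has exactly $m$ components. Each component contains a preimage of $y$, and it contains only one when $W'$ is small. Thus $y$ has exactly $m$ preimages. Since each $W_j$ is mapped onto $W$, there is exactly one preimage in each $W_j$.

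Hence $f^n\colon W_j\cap f^{-n}(B)\to B$ is a proper continuous bijection, and so a homeomorphism. This shows that $f^n$ is a covering over $S$. The inverse of this homeomorphism is a continuous map on the complex manifold $B$, and its graph $\{(y,x)\in B\times W_j:f^n(x)=y\}$ is analytic. It is therefore holomorphic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:down}}
Since $V$ is irreducible and there are finitely many strata, one of them contains a non-empty Zariski open subset of $V$. So there is an algebraic set $A\subsetneq V$ such that $V\setminus A$ is smooth and lies in a single stratum.

By Lemma~\ref{lem:strata}, $f^n\colon f^{-n}(V\setminus A)\to V\setminus A$ is a covering with holomorphic local sections. These sections are embeddings, as $f^n$ is a left inverse. Hence $f^{-n}(V\setminus A)$ is a complex manifold of pure dimension $\dim V$, and $f^n$ maps it locally biholomorphically onto $V\setminus A$.

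Since $f$ is finite, $\dim V'=\dim V$. Thus $V'\setminus f^{-n}(A)$ is a closed analytic subset of this manifold, of the same pure dimension, and so is a union of its connected components. The theorem follows.\qed

\section{Eigenvalues: Proof of Theorem \ref{thm:eig}}\label{sec:eig}

For a fixed point outside $P$, the local inverses of the iterates are defined on a common neighbourhood and form a normal family; this is the starting point of \cite{Le22}. At a critical fixed point there is no local inverse. We shall instead invert $f$ on an invariant manifold corresponding to the non-zero eigenvalues. At first this manifold is only formal, and the main step is to show that it is algebraic.

\subsection{Dynamical tools: recurrent discs}
The following lemma rules out neutral behaviour in any direction.

\begin{lemma}[No recurrent discs]\label{lem:recurrent}
Let $\gamma,\gamma_i\colon\D\to\PP^k$ be holomorphic maps such that $\gamma_i\to\gamma$ and $f^{n_i}\circ\gamma_i=\gamma$, where $n_i\to\infty$. Then $\gamma$ is constant.
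\end{lemma}

\begin{proof}
Suppose not. The preimage under $\gamma$ of a stratum is either discrete or has discrete complement. So, after restricting to a smaller disc, we may assume that $\gamma(\D)$ lies in a coordinate ball of a stratum $S$.

For a coordinate ball $B\subset S$, let $\LL(B)$ be the set of limits of sequences $g_i\colon B\to\PP^k$, where $g_i$ is a section of $f^{m_i}$ and $m_i\to\infty$. By Lemma~\ref{lem:ueda} and a diagonal argument, $\LL(B)$ is a compact family of Fatou maps. If $y\in B\cap B'$, then each element of $\LL(B)$ has the same germ at $y$ as some element of $\LL(B')$. To see this, use Lemma~\ref{lem:strata} to choose sections over $B'$ with the same values at $y$, and pass to a subsequence.

Let $K$ be the set of points of $S$ that are non-isolated fixed points of an element of some $\LL(B)$. This set is not empty. Indeed, if $\gamma(\D)\subset B$, then by Lemma~\ref{lem:strata} we have $\gamma_i=g_i\circ\gamma$ for a section $g_i$ of $f^{n_i}$ over $B$, and any limit $g$ of $(g_i)$ satisfies $g\circ\gamma=\gamma$.

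Next we show that $K$ is closed in $S$. Let $y_j\in K$ tend to $y\in S$, and let $B$ be a coordinate ball centred at $y$. For large $j$ there is $h_j\in\LL(B)$ whose set of fixed points, which is analytic in $B$, has positive dimension at $y_j$. We may assume that $h_j\to h\in\LL(B)$. A ball contains no compact analytic set of positive dimension, so any small sphere about $y$ contains a fixed point of $h_j$ for all large $j$. It therefore contains a fixed point of $h$. Hence $y\in K$.

Finally, let $y$ be a non-isolated fixed point of $g\in\LL(B)$. There is a non-constant holomorphic map $\phi\colon\D\to B$ with $\phi(0)=y$ whose image consists of fixed points of $g$. Then $\phi(\D)\subset K$, and $\phi=g\circ\phi$ is a Fatou map. This contradicts Lemma~\ref{lem:max}, applied with $A=\overline S\setminus S$.
\end{proof}

\begin{remark}
In particular, $f$ has no Siegel discs or Herman rings: if a holomorphic map $\gamma$ on a round disc or annulus centred at $0$ satisfies $f(\gamma(t))=\gamma(\lambda t)$ with $|\lambda|=1$, then it is constant.
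\end{remark}

\subsection{Proof of Theorem \ref{thm:eig}}
There is nothing to prove if $e=0$, so let $e\geq1$. After replacing $f$ by an iterate, we may assume that $p$ is fixed and that $Df(p)$ has rank $e$. Choose affine coordinates $(z,w)\in\C^e\times\C^{k-e}$ centred at $p$ in which
\[
f(z,w)=\bigl(Lz+\alpha(z,w),\ \beta(z,w)\bigr),
\]
where $L$ is invertible and $\alpha,\beta$ vanish to order at least two. There is a unique formal series $\psi=\sum_{m\geq2}\psi_m$, with $\psi_m\colon\C^e\to\C^{k-e}$ homogeneous of degree $m$, such that
\[
\psi\bigl(Lz+\alpha(z,\psi(z))\bigr)=\beta(z,\psi(z)).
\]
Indeed, the terms of degree $m$ in this equation express $\psi_m\circ L$ in terms of $\psi_2,\dots,\psi_{m-1}$. Set $\iota(z):=(z,\psi(z))$ and $\varphi(z):=Lz+\alpha(\iota(z))$. Then $\varphi$ is an invertible formal map, and
\begin{equation}\label{eq:invariant}
f\circ\iota=\iota\circ\varphi.
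\end{equation}

The polynomials $h\in\C[z,w]$ with $h\circ\iota=0$ form a prime ideal $I$. Let $V\subset\PP^k$ be the closure of its zero set, an irreducible variety through $p$, and put $q:=\dim V$. The functions $z_1,\dots,z_e$ are algebraically independent modulo $I$, so $q\geq e$. If $h\in I$, then $h\circ f$ is a rational function, regular at $p$, whose numerator lies in $I$ by \eqref{eq:invariant}. Thus $f(V)\subset V$, and $f(V)=V$ because $f$ is finite. Let $A\subsetneq V$ be given by Theorem~\ref{thm:down}.

We begin with a lower bound for Jacobians that is uniform in $n$.

\begin{lemma}\label{lem:jacobian}
There are a polynomial $a\notin I$ vanishing on $A\cap\C^k$, a neighbourhood $O$ of $p$ and a constant $C$ such that
\[
|a(f^n(x))|^q\leq C\,\Bigl\|{\textstyle\bigwedge^q}Df^n(x)\Bigr\|
\]
whenever $n\geq1$, $x\in V\cap O$ and $f^n(x)\in O$.
\end{lemma}

\begin{proof}
Choose $q$ of the affine coordinates, say $x_1,\dots,x_q$, which form a transcendence basis of the function field of $V$. The derivations $\partial/\partial x_l$ extend to this field. After multiplication by a common denominator $a_1\notin I$, they are induced by polynomial vector fields on $\C^k$ that preserve $I$. Multiply these fields by a polynomial $a_2\notin I$ vanishing on $A\cap\C^k$, call the results $\xi_1,\dots,\xi_q$, and set $a:=a_1a_2$. On $V$ we have $\xi_l(x_j)=a\,\delta_{lj}$, so
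\begin{equation}\label{eq:wedge}
|a|^q\leq\|\xi_1\wedge\dots\wedge\xi_q\|\quad\text{on }V\cap\C^k.
\end{equation}

The local flow $\Phi_l^t$ of $\xi_l$ preserves $V$ and fixes the points of $A$, so it preserves $V\setminus A$. Let $O$ be a bounded neighbourhood of $p$. For some $t_0>0$, the maps $t\mapsto\Phi^t_l(y)$ with $y\in\overline O$ are defined for $|t|<t_0$ and form a compact family. By Lemma~\ref{lem:ueda}(b), all their holomorphic lifts, under all iterates of $f$, form a normal family.

Now let $x$ be as in the statement and $y:=f^n(x)$. We may assume that $a(y)\neq0$, so $y\in V\setminus A$. By Theorem~\ref{thm:down}, the disc $t\mapsto\Phi_l^t(y)$ has a lift under $f^n$ which sends $0$ to $x$. Its derivative $v_l$ at $0$ satisfies $Df^n(x)v_l=\xi_l(y)$. By normality, $\|v_l\|$ is bounded independently of $n$ and $x$. The lemma now follows from \eqref{eq:wedge}.
\end{proof}

\begin{lemma}\label{lem:algebraic}
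We have $q=e$, and the series $\psi$ converges.
\end{lemma}

\begin{proof}
Suppose that $q>e$. As $Df(p)$ has rank $e$, we have $\bigwedge^qDf(p)=0$, and hence
\begin{equation}\label{eq:small}
\Bigl\|{\textstyle\bigwedge^q}Df(x)\Bigr\|=O(\|x\|)\quad\text{as }x\to p.
\end{equation}
Since $a\notin I$, there is $z_0\in\C^e$ such that the formal series $a(\iota(tz_0))$ is non-zero. Let $\nu$ be its order in $t$, and fix $n>q\nu$.

The formal arc $\hat\gamma(t):=\iota(\varphi^{-n}(tz_0))$ satisfies the equations of $V$, and $f^n(\hat\gamma(t))=\iota(tz_0)$ by \eqref{eq:invariant}. By Theorem~\ref{thm:artin}, there is a convergent arc $\gamma$ in $V$ with $\gamma\equiv\hat\gamma$ modulo $t^{\nu+1}$. Then $\gamma(0)=p$, and $a\circ f^n\circ\gamma$ has order exactly $\nu$. By Lemma~\ref{lem:jacobian}, the chain rule and \eqref{eq:small}, there is $c>0$ such that, as $t\to0$,
\[
c\,|t|^{q\nu}\leq\Bigl\|{\textstyle\bigwedge^q}Df^n(\gamma(t))\Bigr\|\leq\prod_{j=0}^{n-1}\Bigl\|{\textstyle\bigwedge^q}Df\bigl(f^j(\gamma(t))\bigr)\Bigr\|=O(|t|^n).
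\]
This contradicts the choice of $n$.

Hence $q=e$, and $z_1,\dots,z_e$ is a transcendence basis of the function field of $V$. So each component of $\psi$ is algebraic over $\C(z_1,\dots,z_e)$, and therefore converges.
\end{proof}

Thus $\iota$ and $\varphi$ are germs of holomorphic maps. The next lemma provides a common domain for the inverse iterates.

\begin{lemma}\label{lem:inverse}
There is a ball $B\subset\C^e$ centred at $0$ such that every germ $\iota\circ\varphi^{-n}$ extends to a holomorphic map $g_n\colon B\to\PP^k$ with $f^n\circ g_n=\iota$. The family $(g_n)$ is normal.
\end{lemma}

\begin{proof}
Let $A'$ be the zero set of the non-zero function $a\circ\iota$. Choose $B$ so small that $\iota$ is defined on it and Theorem~\ref{thm:conic} applies. Then $\iota(B\setminus A')\subset V\setminus A$.

Fix $n$. On a smaller ball $B'$, the map $\iota\circ\varphi^{-n}$ takes values in $V$ and, by \eqref{eq:invariant}, is a lift of $\iota$ under $f^n$. The fundamental group of $B'\setminus A'$ surjects onto that of $B\setminus A'$. By Theorem~\ref{thm:down} and the lifting criterion for coverings, this lift extends to a holomorphic lift $g_n$ on $B\setminus A'$.

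Near a point $b\in A'\cap B$, the values of $g_n$ lie close to the finite set $f^{-n}(\iota(b))$, and so they are bounded in some affine chart. By Riemann's theorem, $g_n$ extends to $B$. Normality follows from Lemma~\ref{lem:ueda}(b).
\end{proof}

We can now finish the proof. The maps $g_n$ are equicontinuous and send $0$ to $p$. So there is a ball $B_1$ about $0$ on which their $z$-components $\chi_n$ are all holomorphic, with values in $B$. There is also a smaller ball $B_2$ which all the $\chi_n$ map into one compact subset of $B_1$. The germ of $\chi_n$ at $0$ is $\varphi^{-n}$, so the identity theorem gives
\[
g_n=\iota\circ\chi_n\ \text{ on }B_1,\qquad\chi_{n+m}=\chi_n\circ\chi_m\ \text{ on }B_2.
\]

Choose a sequence $(m_i)$ such that $\chi_{m_i}$ converges on $B_2$ to a map $\kappa$, and $n_i:=m_{i+1}-m_i\to\infty$. Then $\chi_{n_i}\circ\chi_{m_i}\to\kappa$, and hence $\chi_{n_i}\circ\kappa\to\kappa$ by equicontinuity. Consequently,
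\[
g_{n_i}\circ\kappa\to\iota\circ\kappa\qquad\text{and}\qquad f^{n_i}\circ(g_{n_i}\circ\kappa)=\iota\circ\kappa .
\]
By Lemma~\ref{lem:recurrent}, applied to the linear discs through the centre of $B_2$, the map $\iota\circ\kappa$ is constant. Therefore
\[
\lim_{i\to\infty}L^{-m_i}=D\kappa(0)=0,
\]
and so every eigenvalue of $L$ has modulus greater than one. This proves (a). The invariant graph of $\psi$ is then the local unstable manifold of $p$. It lies in $V$, which has dimension $e$ by Lemma~\ref{lem:algebraic}. This proves (b).\qed

\subsection{Proof of Corollary \ref{cor:rep}}
Let $p$ lie on a cycle that avoids $C(f)$. Then $e=k$, so $p$ is repelling by Theorem~\ref{thm:eig}. Passing to an iterate, we may assume that $p$ is fixed. The local inverses $g_n$ of $f^n$ that fix $p$ converge to the constant $p$ on a neighbourhood of $p$.

By \eqref{eq:tower}, their germs at a point of $X$ in this neighbourhood extend to lifts $\tilde g_n$, under $f^n$, of the universal covering map $\widetilde X\to X$. These lifts form a normal family by Lemma~\ref{lem:ueda}(b), so $\tilde g_n\to p$ on all of $\widetilde X$. Thus the iterated preimages of every point of $X$ accumulate at $p$. The support of the measure of maximal entropy is closed, completely invariant, and contained in no hypersurface \cite{Sib99}. It therefore meets $X$, and so contains $p$.\qed

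\end{document}
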